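\documentclass[hidelinks]{article}
\usepackage[utf8]{inputenc}
\usepackage{titlesec}
\usepackage[breaklinks=true]{hyperref}
\usepackage[a4paper]{geometry}
\usepackage[indent=15pt]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\re}{Re}

\titleformat*{\section}{\large\bfseries}
\titleformat*{\subsection}{\normalsize\bfseries}
\title{\vspace{-2em}Optimal Sum of Squares Decompositions in Sobolev Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every non-negative smooth function on \(\R^n\) is a sum of squares of \(C^{1,1}\) functions, and every positive semidefinite smooth matrix function is a sum of squares of Lipschitz vector fields. In high dimensions neither statement can be improved in the H\"older scale. We show that in the Sobolev scale both improve by \(2/p\) derivatives. The summands can be taken in \(W^{s,p}_{\loc}\) for any \(s<2+2/p\) in the scalar case, and for any \(s<1+2/p\) in the matrix case. Both exponents are optimal in every dimension \(n\geq3\).
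\end{abstract}

\section{Introduction}

This paper is about the regularity that can be achieved when a non-negative function on \(\R^n\) is written as a sum of squares (SOS), or when a positive semidefinite matrix function is written as a sum of squares of vector fields:
\[
    f=g_1^2+\cdots+g_\nu^2,\qquad A=B^TB=X_1X_1^T+\cdots+X_\nu X_\nu^T.
\]
We allow \(f\) and \(A\) as many derivatives as needed, and we assume nothing about their degeneracies. For which \(s\) and \(p\) can the summands always be found in \(W^{s,p}_{\loc}(\R^n)\)?

Two classical results hold in every dimension. Fefferman \& Phong \cite{FP} proved that a non-negative \(C^{3,1}\) function is a finite SOS of \(C^{1,1}\) functions; see also \cite{Guan,Tataru}. Freidlin \cite{Freidlin} and Phillips \& Sarason \cite{PS} proved that \(\sqrt A\) is Lipschitz when \(A\) has bounded second derivatives. In one variable much more is true, since by a theorem of Bony \cite{Bony} a non-negative \(C^{2k}\) function is a sum of two squares of \(C^k\) functions. MacDonald \cite{Mac} studies such `half-regular' decompositions of \(C^{k,\alpha}(\R^n)\) functions, and shows that they always exist when \(k\leq3\).

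In high dimensions the H\"older scale has nothing further to offer. Bony, Broglia, Colombini \& Pernazza \cite{BBCP} found non-negative smooth functions on \(\R^4\) which are not sums of squares of \(C^2\) functions, and Korobenko \& Sawyer \cite{KS2} gave a \(3\times3\) matrix function on \(\R^3\) which is not a SOS of \(C^{1,\delta}\) vector fields. Work on hypoellipticity nevertheless calls for more derivatives, and this led to the question of when they can be had \cite[Problem 1]{KS1}. The positive results of \cite{KS1,KS2,Mac} in this direction impose differential inequalities on \(f\) or \(A\). For \(n\geq3\) we know of no earlier result which gains any smoothness over the two classical theorems for all smooth data.

The algebraic theory suggests measuring regularity differently. By Artin's theorem a non-negative polynomial is a SOS of rational functions, and by a theorem of Cassels \cite{Cassels} any one variable can be removed from the denominators. The points at which a pole is unavoidable therefore form a set of codimension at least two. If smooth functions behaved in the same way, the worst singularity of a \(C^{1,1}\) summand would resemble a function of two variables which is homogeneous of degree two. Such a function lies in \(W^{s,p}_{\loc}\) for \(s<2+2/p\).

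Our main results confirm this picture. Theorem \ref{main 1} treats functions, Theorem \ref{main 2} treats matrices, and Theorem \ref{main 3} shows that both are sharp.

\begin{thm}\label{main 1}
Let \(n\geq1\) and \(\e>0\). There are integers \(N\) and \(\nu\) such that every non-negative \(f\in C^N(\R^n)\) is a sum of \(\nu\) squares of \(C^{1,1}_{\loc}\) functions which belong to \(W^{s,p}_{\loc}(\R^n)\) whenever
\[
    1\leq p<\infty\qquad\textrm{and}\qquad s<2+\frac{2-\e}{p}.
\]
\end{thm}

\begin{thm}\label{main 2}
Let \(n,r\geq1\) and \(\e>0\). There are integers \(N\) and \(\nu\) such that every positive semidefinite \(r\times r\) matrix function \(A\in C^N(\R^n)\) is a sum of \(\nu\) squares of locally Lipschitz vector fields which belong to \(W^{s,p}_{\loc}(\R^n)\) whenever
\[
    1\leq p<\infty\qquad\textrm{and}\qquad s<1+\frac{2-\e}{p}.
\]
\end{thm}

\begin{thm}\label{main 3}
Let \(n\geq3\) and \(r\geq2\). There is a non-negative \(f\in C^\infty(\R^n)\) which is not a finite SOS in \(W^{s,p}_{\loc}\) for any \(1\leq p<\infty\) and \(s>2+2/p\). There is a positive semidefinite \(r\times r\) matrix function \(A\in C^\infty(\R^n)\) which is not a finite SOS in \(W^{s,p}_{\loc}\) for any \(1\leq p<\infty\) and \(s>1+2/p\).
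\end{thm}

For example, given \(p<2\), every non-negative smooth function is a SOS of functions with three derivatives in \(L^p_{\loc}\). Likewise, every operator \(\sum a_{ij}\partial_i\partial_j\) with smooth coefficients and \((a_{ij})\geq0\) can be put in H\"ormander's form \(X_1^2+\cdots+X_\nu^2+X_0\), with \(X_j\in W^{2,p}_{\loc}\) for \(j\geq1\) and \(X_0\in W^{1,p}_{\loc}\). When \(n\geq3\), both statements are false for \(p>2\).

We deduce the first two theorems from the following result. It says that, to any prescribed order, the singularities of a decomposition can be confined to codimension \(2-\e\).

\begin{thm}\label{main 4}
Given \(n,r,K\) and \(\e>0\), there are \(N\) and \(C\) with the following property. Let \(A\) be a positive semidefinite \(r\times r\) matrix function supported in the unit ball, with \(\|A\|_{C^N}\leq1\). Then \(A=B^TB\), where \(B\) has at most \(C\) rows and
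\begin{itemize}
    \item[(1)] \(\|B\|_{C^{0,1}}\leq C\), and \(\|B\|_{C^{1,1}}\leq C\) if \(r=1\),
    \item[(2)] for each \(0<t\leq1\) and all \(z\) outside a set of measure \(Ct^{2-\e}\), the map \(B\) is within \(Ct^K\) of a polynomial of degree at most \(C\) on the ball of radius \(t\) about \(z\).
\end{itemize}
\end{thm}

We do not settle the critical cases \(s=2+2/p\) and \(s=1+2/p\), and we make no claim of sharpness in the plane. Nor do we try to optimize \(N\) or \(\nu\).

Sections 2 and 3 collect the tools we need. In Section 4 we study non-negative polynomials in one variable with smooth coefficients, and we prove the estimate responsible for codimension two. Theorem \ref{main 1} is proved in Section 5. Section 6 contains a smooth counterpart of Cassels' theorem, from which Theorem \ref{main 2} follows in Section 7. Theorem \ref{main 4} is proved along the way, and Theorem \ref{main 3} is proved in Section 8.

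Several of our tools are borrowed. The stopping-time decomposition comes from \cite{FP,Tataru}, and its combination with a polynomial factorization from \cite{Bony}. Rescaling a polynomial by the size of its roots in order to split it is standard in the regularity theory of roots, where optimal Sobolev exponents were found by Ghisi \& Gobbino \cite{GG} and Parusi\'nski \& Rainer \cite{PR}. Cancelling poles by unitary factors goes back to \cite{Cassels}, and we use a matrix form close to that of Hanselka \& Sinn \cite{HS}. Building counterexamples from rescaled polynomials is an idea of \cite{BBCP}.

\section{Preliminaries}

Throughout, \(K\geq1\) and \(0<\e\leq\frac14\) are arbitrary. Each statement below involves an integer \(N\), which depends only on \(n\), \(K\), \(\e\) and the other exponents, degrees and matrix sizes named in the statement. A smooth function is \emph{controlled} if we have a bound for its \(C^N\) norm. The constants \(C\) and \(c\) may depend on these parameters, on the bounds assumed and on the size of the domains. The integer \(N\) never depends on the bounds or the domains. We write \(D(z,t)\) for a ball and \(Q_0\) for a unit cube. All maps have at most \(C\) components.

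\subsection*{Approximation by Polynomials}

From now on \(t\in\{1,\frac12,\frac14,\dots\}\), and \(T\) is the power of two with \(t^{1-\e}\leq T<2t^{1-\e}\).

Let \(u\) be a bounded continuous map on a convex set \(U\). We call \(u\) \emph{good} at \((z,t)\) if it is within \(Ct^K\) of a polynomial of degree at most \(C\) on \(D(z,t)\cap U\), and \emph{bad} otherwise. Set
\[
    \beta(u,t)=|\{z\in U:u\textrm{ is bad at }(z,t)\}|,\qquad \E(u)=\sum_t t^{\e-2}\beta(u,t).
\]
We call \(u\) \emph{regular} if \(\E(u)\leq C\). Since our statements are made for every \(\e\), it will always suffice to prove \(\beta(u,t)\leq Ct^{2-3\e}\) for small \(t\). The following facts hold after enlarging \(C\).
\begin{itemize}
    \item[(G1)] Sums and products of bounded maps which are good at \((z,t)\) are good there.
    \item[(G2)] If \(|\nabla^ju|\leq Ct^{-b}T^{-j}\) on \(D(z,t)\) for some \(j\geq(K+b)/\e\), then \(u\) is good at \((z,t)\). If also \(|u|\leq Ct^{-b}\), then \(uv\) is good whenever \(v\) is bounded and good with exponent \(K+b\).
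    \item[(G3)] Composition with a controlled diffeomorphism multiplies \(1+\E(u)\) by at most \(C\).
    \item[(G4)] Let \(u(z)=\ell^b\tilde u((z-z_0)/\ell)\), where \(b\geq0\) and \(\ell\in[T,1]\) is dyadic. Then \(\beta(u,t)\leq t^{2-\e}\ell^{n-2+\e}\E(\tilde u)\), if \(\E(\tilde u)\) is computed with \(K/\e\) in place of \(K\).
\end{itemize}
Here (G2) is Taylor's theorem and (G4) is a change of variables. For (G3), replace the diffeomorphism by a Taylor polynomial, and note that a polynomial of bounded degree which is bounded on \(D(z,t)\) has gradient \(O(1/t)\) there. In view of (G4), any result applied on a rescaled cube is understood to be applied with exponent \(K/\e\).

\begin{lem}\label{lem:sob}
Let \(k\in\{1,2\}\), and let \(u\in C^{k-1,1}(\R^n)\) be compactly supported and regular with \(K=4\). Then \(u\in W^{s,p}(\R^n)\) for \(1\leq p<\infty\) and \(s<k+(2-\e)/p\).
\end{lem}

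\begin{proof}
Fix \(j>4\) larger than the degree of the approximating polynomials. The difference \(\Delta_h^ju\) is \(O(|h|^k)\) everywhere, and it is \(O(|h|^4)\) outside a set of measure \(C|h|^{2-\e}\). Hence \(\|\Delta^j_hu\|_p\leq C|h|^{k+(2-\e)/p}\) for small \(h\). The claim follows from the description of Besov spaces by differences \cite{Triebel}.
\end{proof}

\subsection*{Two Measure Estimates}

\begin{lem}\label{lem:sublevel}
Let \(u\) be controlled on \(\R^d\), let \(0<\delta\leq1\) and let \(\tau>0\). In a given ball, outside a set of measure \(C\tau\delta^{-1/N}\), we have \(\tau^i|\nabla^iu|\leq|u|+\delta\) for \(1\leq i<N\).
\end{lem}

\begin{proof}
Cover the ball by cubes of side \(\ell=c\delta^{1/N}\). We may assume \(\tau\leq\ell\). On each cube a Taylor polynomial \(q\) of degree less than \(N\) satisfies \(\tau^i|\nabla^i(u-q)|\leq\delta/2\) for \(0\leq i<N\). A polynomial \(v\) in one variable satisfies \(C\tau|v'|\leq|v|\) except within distance \(O(\tau)\) of its roots. Apply this to every partial derivative of \(q\) along every coordinate line. By Fubini's theorem, \(\tau^i|\nabla^iq|\leq|q|\) for all \(i\) outside a fraction \(C\tau/\ell\) of the cube.
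\end{proof}

We also use standard facts from semialgebraic geometry \cite{vdD}. Semialgebraic choice, \(C^j\) cell decomposition and monotonicity all hold with complexity bounded in terms of the complexity of the data. The \(\tau\)-neighbourhood of a hypersurface of bounded degree meets the unit ball in a set of measure \(O(\tau)\) \cite{Wongkew}.

\begin{lem}\label{lem:semialg}
Let \(F\) be a bounded semialgebraic map of bounded complexity on a ball of radius \(\omega\) in \(\R^d\), and fix \(j_0\). For all \(x\) outside a fraction \(C\tau/\omega\) of the ball, \(F\) is \(C^{j_0}\) on \(D(x,\tau)\) and satisfies \(|\nabla^jF|\leq C\tau^{-j}\) there for \(j\leq j_0\).
\end{lem}

\begin{proof}
We may assume that \(\omega=1\) and that \(F\) is scalar with \(|F|\leq1\). Outside a hypersurface, \(F\) is \(C^{j_0}\). On almost every coordinate line each \(\partial^\alpha F\) has boundedly many intervals of monotonicity. So the set where \(|\partial^\alpha F|\leq\tau^{-|\alpha|}\) but \(|\partial_i\partial^\alpha F|>\tau^{-|\alpha|-1}\) has measure \(O(\tau)\). Thus the required bounds hold outside a semialgebraic set of bounded complexity and measure \(O(\tau)\). Its boundary lies in a hypersurface of bounded degree, so its \(\tau\)-neighbourhood also has measure \(O(\tau)\).
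\end{proof}

\subsection*{Preparation}

Write \(z=(x,y)\in\R^{n-1}\times\R\). A \emph{Weierstrass polynomial} will mean a non-negative function
\[
    P(x,y)=y^{2m}+a_1(x)y^{2m-1}+\cdots+a_{2m}(x)
\]
whose coefficients are controlled on \(\R^{n-1}\). Its roots have size \(O(\eta(x))\), where \(\eta=\max_j|a_j|^{1/j}\), and we put \(\eta_*=\sup\eta\). A function \(f\) has \emph{type less than} \(d\) on a set if \(\max_{i<d}|\nabla^if|\geq c\) there. We need Malgrange's preparation theorem with uniform bounds.

\begin{lem}\label{lem:prep}
Let \(f\geq0\) be controlled and of type less than \(d\) on \(5Q_0\). On a ball of radius \(c\) about any point of \(4Q_0\) we have, after a rigid motion, \(f=uP\), where \(u\geq c\) and \(P\) is a Weierstrass polynomial of degree less than \(d\). Any prescribed number of derivatives of \(u\) and of the coefficients of \(P\) are bounded by \(C\), provided that \(N\) is large enough.
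\end{lem}

\begin{proof}
The functions in question form a precompact subset of \(C^{N-1}\). It therefore suffices to treat all \(f\) near a given limit \(f_0\), in a neighbourhood of a given point which we take as the origin. Choose the \(y\)-axis so that \(f_0(0,y)\) vanishes to exact order \(e<d\). The division theorem \cite{Mather}, \cite[\S7.5]{Hor} gives
\[
    f=q(x,y,b)\,(y^e+b_1y^{e-1}+\cdots+b_e)+\sum_{j=1}^er_j(x,b)y^{e-j}
\]
near the origin. Here \(q\) and \(r_j\) depend linearly on \(f\), and for large \(N\) a prescribed number of their derivatives are bounded by \(C\|f\|_{C^{N-1}}\). For \(f=f_0\), at the origin, we have \(q\neq0\) and \(r=0\), and \(\partial r/\partial b\) is invertible. The implicit function theorem solves \(r(x,b)=0\) for \(b=a(x)\), uniformly for \(f\) near \(f_0\). This gives \(f=uP\).

The roots of \(P\) lie near \(0\), where \(u\) does not vanish, so its real roots have even multiplicity. Hence \(P\geq0\) and \(u>0\). Finally, extend the coefficients by composing them with a smooth map of \(\R^{n-1}\) into their domain which is the identity near \(0\).
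\end{proof}

\subsection*{An Algebraic Result}

The next lemma is an approximate form of the pole cancellation in \cite{Cassels,HS}. For a matrix polynomial \(V\) we write \(V^*(Y)=V(\bar Y)^*\).

\begin{lem}\label{lem:descent}
Let \(p=\prod_{i=1}^m(Y-\zeta_i)(Y-\bar\zeta_i)\), with each \(\zeta_i\) in a fixed compact subset of the upper half-plane. Let \(V\) be a matrix polynomial with bounded degree and coefficients, and suppose that the remainder of \(V^*V\) modulo \(p\) is \(O(\delta)\), where \(0<\delta\leq1\). Then there are orthogonal projections \(\Pi_i\) such that, with
\[
    E_i=(Y-\zeta_i)\Pi_i+(Y-\bar\zeta_i)(I-\Pi_i),
\]
the remainder of \(E_m\cdots E_1V\) modulo \(p\) is \(O(\delta^{2^{-m}})\). For real \(Y\), the matrix \(E_m\cdots E_1/\sqrt p\) is unitary.
\end{lem}

\begin{proof}
Put \(p_1=(Y-\zeta_1)(Y-\bar\zeta_1)\), \(F=V(\zeta_1)\) and \(G=V(\bar\zeta_1)\), so that \(G^*F=O(\delta)\). Let \(\Pi_1\) be the spectral projection of \(FF^*\) for \([\delta,\infty)\). Then \((I-\Pi_1)F\) and \(\Pi_1G\) are \(O(\sqrt\delta)\). So \(E_1V\) is \(O(\sqrt\delta)\) at both roots of \(p_1\), and \(E_1V=p_1V_1+O(\sqrt\delta)\) for a bounded polynomial \(V_1\). Since \(E_1^*E_1=p_1I\), we get \(V^*V=p_1V_1^*V_1+O(\sqrt\delta)\). The remainder of \(V_1^*V_1\) modulo \(p/p_1\) is therefore \(O(\sqrt\delta)\), and we finish by induction on \(m\).
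\end{proof}

\section{Partition Of Unity}

We call \(\Lambda:\R^n\to[0,\infty)\) \emph{moderate} if \(\Lambda(z)\leq C(\Lambda(z')+|z-z'|)\) for all \(z\) and \(z'\). Such a function is comparable to the \(1\)-Lipschitz function \(\Lambda_1(z)=\inf_{z'}(\Lambda(z')+|z-z'|)\). Fix a small \(c_0>0\), and consider the maximal dyadic cubes \(Q\) whose side \(\ell=\ell(Q)\) is at most \(c_0\inf_Q\Lambda_1\). We call these the \emph{cubes of} \(\Lambda\).

By the usual Whitney argument (see for instance \cite[\S3]{Mac}), they tile \(\{\Lambda>0\}\), we have \(\Lambda\approx\ell\) on \(5Q\), and each \(5Q\) meets boundedly many others. There are smooth functions \(\psi_Q\) supported in \(2Q\) such that
\[
    \sum_Q\psi_Q^2=1\quad\textrm{on }\{\Lambda>0\},\qquad|\nabla^j\psi_Q|\leq C_j\ell^{-j}.
\]
We only use cubes near a given bounded set, so we may assume \(\ell\leq1\). To \emph{rescale} a function on \(Q\) means to dilate \(Q\) to a unit cube.

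Given matrix functions \(u_Q\) on the cubes \(3Q\), we combine them in one of two ways. The usual way is to \emph{stack} them, forming the block column \((\psi_Qu_Q)_Q\). This makes every component oscillate on every cube. For \(f=y^4\) the oscillation accumulates along a whole hyperplane, which we cannot afford.

The second way leaves one block uncut. Write \(u_Q=(u_Q',u_Q'')\), where the top blocks \(u_Q'\) all have the same size. To \emph{merge} the \(u_Q\) is to form the block column
\[
    u=\bigg(\sum_Q\psi_Q^2u_Q',\ \ \Big(\tfrac{1}{\sqrt2}\psi_Q\psi_{\tilde Q}(u_Q'-u_{\tilde Q}')\Big)_{Q,\tilde Q},\ \ (\psi_Qu_Q'')_Q\bigg).
\]
Expanding the squares shows that in both cases \(u^*u=\sum_Q\psi_Q^2u_Q^*u_Q\). Blocks with disjoint supports can be added together, so boundedly many rows suffice. Merging has one more property: if at some point every relevant \(u_Q\) is within \(\delta\) of \((v,0)\), then \(u\) is within \(C\delta\) of \((v,0)\) there.

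Our first moderate function is a higher-order version of the one in \cite{FP}.

\begin{lem}\label{lem:rho}
Let \(f\geq0\) be controlled and let \(M\geq2\). Then \(\rho=\max_{i<2M}|\nabla^if|^{1/(2M-i)}\) is moderate. For each cube \(Q\) of \(\rho\), the rescaling of \(\ell^{-2M}f\) is controlled and of type less than \(2M\) on \(5Q_0\).
\end{lem}

\begin{proof}
Taylor's theorem gives \(|\nabla^if(z)|\leq C(\rho(z')+|z-z'|)^{2M-i}\) for \(i<2M\). The second statement holds because \(\rho\approx\ell\leq1\) on \(5Q\).
\end{proof}

\section{Local Decompositions}

In this section we fix a ball \(U\) and a Weierstrass polynomial \(P\) of degree \(2m\geq2\) with \(a_1=0\). The zeros of \(P\) lie in a slab about \(\{y=0\}\) of thickness \(O(\eta)\). We attach two further lengths to \(x\in\R^{n-1}\):
\begin{align*}
    \sigma(x)&=\max_{0\leq i<j\leq2m}|\nabla^ia_j(x)|^{1/(j-i)},\\
    \phi(x)&=\max\big\{\tau\geq0:\tau^N\leq\eta(x)^{2m},\ \ \tau^i|\nabla^ia_j(x)|\leq\eta(x)^j\textrm{ for }1\leq i<N\textrm{ and all }j\big\}.
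\end{align*}
As in Lemma \ref{lem:rho}, \(\sigma\) is moderate. Also \(\eta\leq\sigma\leq C\eta_*\), by interpolation between \(a_j\) and \(\nabla^ja_j\). The length \(\phi\) is the distance over which the slab keeps its shape. Indeed, if \(|x'-x|\leq\kappa\phi(x)\), where \(\kappa\leq1\) and \(\phi(x)>0\), then Taylor's theorem gives
\begin{equation}\label{eq:frozen}
    |a_j(x')-a_j(x)|\leq C\kappa\,\eta(x)^j,\qquad|\nabla^ia_j(x')|\leq C\eta(x)^j\phi(x)^{-i}\quad(i\leq N).
\end{equation}
For small \(\kappa\) this implies \(\eta(x')\approx\eta(x)\) and \(\phi(x')\geq c\phi(x)\), so \(\phi\) is moderate.

We use the cubes of \(\Lambda=|y|+\sigma(x)+\phi(x)\). Choose \(C_0\) large, and then \(c_0\) small. A cube with centre \((x_Q,y_Q)\) is \emph{outer} if \(|y_Q|>C_0(\sigma(x_Q)+\phi(x_Q))\). Otherwise it is \emph{thick} if \(\phi(x_Q)<\sigma(x_Q)\), and \emph{frozen} if \(\phi(x_Q)\geq\sigma(x_Q)\). We rescale about the point \((x_Q,0)\), and set \(P^Q(x,y)=\ell^{-2m}P(x_Q+\ell x,\ell y)\).

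\begin{lem}\label{lem:cubes}
The function \(P^Q\) is controlled, and the following hold on \(5Q\) or its rescaling.
\begin{itemize}
    \item[(1)] If \(Q\) is outer, then \(P\approx y^{2m}\approx\ell^{2m}\) and \(P=y^{2m}(1+O(\eta/|y|))\).
    \item[(2)] If \(Q\) is thick, then \(\sigma\approx\ell\) and \(P^Q\) has type less than \(2m\).
    \item[(3)] If \(Q\) is frozen, then \(\sigma\approx\eta\approx\theta\ell\) for a number \(0<\theta\leq C\), and \(P^Q=\theta^{2m}p(x,y/\theta)\), where \(p\) is monic with controlled coefficients. Moreover, one of the following holds.
    \begin{itemize}
        \item[(a)] The roots of \(p\) are at distance at least \(c\) from \(\R\), and \(p=|p_+|^2\) for a complex monic \(p_+\) with controlled coefficients.
        \item[(b)] We have \(p=p_1p_2\), where \(p_1\) and \(p_2\) are non-negative, monic and of lower degree, with controlled coefficients. The roots of \(p_1\) are at distance at least \(c\) from those of \(p_2\).
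    \end{itemize}
\end{itemize}
\end{lem}

\begin{proof}
The first statement follows from \(|y|\leq C\ell\) and \(|\nabla^ia_j|\leq C\ell^{j-i}\). On an outer cube we have \(\eta\leq\sigma\leq C(C_0^{-1}+c_0)|y|\), which gives \textit{(1)}.

On a thick cube \(\Lambda\approx\sigma(x_Q)\), so \(\sigma\approx\ell\) throughout \(5Q\). Since \(\nabla_x^i\partial_y^{2m-j}P(x,0)=(2m-j)!\,\nabla^ia_j(x)\), some derivative of \(P^Q\) of order less than \(2m\) is at least \(c\) in size at \((x,0)\). This persists for small \(|y|\), and for other \(y\) we use \(\partial_y^{2m-1}P^Q=(2m)!\,y\). This proves \textit{(2)}.

Let \(Q\) be frozen. At \(x_Q\) we have \(\sigma^{j-i}=|\nabla^ia_j|\leq\eta^j\phi^{-i}\) for some \(i<j\), and hence \(\sigma=\eta\leq\phi\approx\ell\). Put \(\theta=\eta(x_Q)/\ell\). By \eqref{eq:frozen} we have \(\sigma\approx\eta\approx\theta\ell\) on \(5Q\), and the coefficients \(a_j(x_Q+\ell x)/\eta(x_Q)^j\) of \(p\) are controlled and vary by \(O(c_0)\).

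The polynomial \(p_0=p(0,\cdot)\) lies in a fixed compact set of non-negative monic polynomials. Its roots sum to zero and are not all zero, so they are not all equal. If none is real, we separate the roots in the upper half-plane from their conjugates. Otherwise we separate one real root, with its multiplicity, from the others. Coprime factors depend smoothly on the polynomial near \(p_0\), uniformly by compactness. So for small \(c_0\) the factorization extends over \(5Q\). In the second case the real roots of each factor have even multiplicity, so both factors are non-negative.
\end{proof}

In case \textit{(3)} we extend the coefficients from the rescaled \(4Q\) as at the end of the proof of Lemma \ref{lem:prep}. In case \textit{(3b)} this gives \(P^Q=P_1P_2\) on that cube, for Weierstrass polynomials \(P_1\) and \(P_2\) of lower degree with \(\eta_*\leq C\theta\).

The next lemma is the source of codimension two. Unless the slab is negligibly thin, \(\Lambda\) can only be small if \(|y|\) and \(\phi\) are both small, and each condition costs one dimension. Put \(K_0=4m^2K\), and call a point \(z\) \emph{thin} at scale \(t\) if \(\sigma\leq T^{K_0}\) on \(D(z,4T)\).

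\begin{lem}\label{lem:count}
If \(N\) is large enough, then for each small \(t\) there are a set \(Z\) and a family of cubes \(\mathcal F\) satisfying
\[
    |Z|\leq CT^{2-\e},\qquad\sum_{Q\in\mathcal F}\ell(Q)^{n-2+\e}\leq CT^{-\e},
\]
with the following property. If \(z\in U\setminus Z\) is not thin and \(2Q\) meets \(D(z,t)\), then \(\ell(Q)\geq T\), \(D(z,4T)\subset3Q\), and \(Q\) is outer or belongs to \(\mathcal F\).
\end{lem}

\begin{proof}
Let \(S\) be the set of \(x\) in a large fixed ball such that \(\sigma>T^{K_0+1}\) somewhere on \(D(x,4T)\). We claim that
\begin{equation}\label{eq:codim}
    |\{x\in S:\phi(x)\leq\tau\}|\leq C\tau T^{-\e}\qquad\textrm{for }\tau\geq T.
\end{equation}
We may assume \(\tau<T^\e\). Fix an integer \(N_0>2m(K_0+2)\). If \(x\in S\) and \(T\) is small, then Taylor's theorem shows that \(|\nabla^ia_j(x)|\geq T^{N_0}\) for some \(j\) and some \(i<N_0\). Put \(\delta=T^{4mN_0}\) and take \(N\geq4mN_0/\e\), so that \(\delta^{1/N}\geq T^\e\). By Lemma \ref{lem:sublevel}, outside a set of measure \(C\tau T^{-\e}\) we have
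\[
    (4\tau)^i|\nabla^ia_j|\leq|a_j|+\delta\qquad\textrm{for all }i<N\textrm{ and all }j.
\]
At such a point of \(S\), some \(|a_j|\) is at least \(\frac12T^{2N_0}\). As \(j\geq2\), we get \(\eta\geq T^{2N_0}\), and so \(\delta\leq\eta^j\) for every \(j\). Hence \((2\tau)^i|\nabla^ia_j|\leq\eta^j\) for \(1\leq i<N\), and \(\phi\geq\min\{2\tau,\delta^{1/N}\}>\tau\). This proves \eqref{eq:codim}.

Since \(|y|\leq\Lambda\), the set \(Z_\tau=\{(x,y):x\in S,\ \Lambda\leq\tau\}\) has measure at most \(C\tau^2T^{-\e}\). Let \(Z=Z_{C_1T}\) for a large constant \(C_1\). Let \(\mathcal F\) consist of the cubes near \(U\) with \(\ell\geq T\) on which \(\sigma>T^{K_0+1}\). Those of side \(\ell\) lie in \(Z_{C\ell}\), so there are at most \(C\ell^{2-n}T^{-\e}\) of them. This gives both estimates.

If \(z\notin Z\) is not thin, then \(\Lambda(z)>C_1T\), which gives the first two assertions about \(Q\). If \(Q\) is not outer, the values of \(\sigma\) on \(5Q\) are comparable by Lemma \ref{lem:cubes}. They are therefore at least \(cT^{K_0}\), and \(Q\in\mathcal F\).
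\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{main 1}}{1}}

We prove by induction on \(n\) that a controlled \(f\geq0\) supported in a fixed ball can be written as \(|g|^2\), where \(g\) is regular and \(\|g\|_{C^{1,1}}\leq C\). This is trivial for \(n=0\). Assume it in dimension \(n-1\). We first treat polynomials, keeping track of the leading square.

\begin{lem}\label{lem:scalar}
Let \(P\) be a Weierstrass polynomial of degree \(2m\). On any fixed ball we have \(P=|g|^2\), where \(g\) is regular, \(\|g\|_{C^{1,1}}\leq C\), and \(|g-(y^m,0)|\leq C\eta_*\).
\end{lem}

\begin{proof}
The case \(m=0\) is trivial. Otherwise the substitution \(y\mapsto y-a_1(x)/2m\), which moves points by \(O(\eta_*)\), lets us assume \(a_1=0\). If \(m=1\) then \(P=y^2+a_2(x)\), and we take \(g=(y,G(x))\), where \(|G|^2=a_2\) is given by the result in dimension \(n-1\).

Let \(m\geq2\), and assume the lemma in lower degrees. By Lemma \ref{lem:prep} and a finite partition of unity, we obtain the following.
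\begin{itemize}
    \item[(\(*_m\))] A controlled \(f\geq0\) of type less than \(2m\) on \(5Q_0\) equals \(|g|^2\) on \(4Q_0\), where \(g\) is regular and \(\|g\|_{C^{1,1}}\leq C\).
\end{itemize}
For each cube of Section 4 we define \(g_Q\) on \(3Q\), with \(|g_Q|^2=P\), as \(\ell^m\) times a map \(g^Q\) in the rescaled variables. On an outer cube let \(g^Q=(\sgn(y)^m\sqrt{P^Q},0)\). On a thick cube apply (\(*_m\)) to \(P^Q\). On a frozen cube in case \textit{(a)}, let \(g^Q\) consist of the real and imaginary parts of \(\theta^mp_+(x,y/\theta)\). In case \textit{(b)}, let \(g^Q\) be the tensor product of the maps which the lemma provides for \(P_1\) and \(P_2\).

Each \(g^Q\) is regular and bounded in \(C^{1,1}\), and on frozen cubes \(g^Q=(y^m,0)+O(\theta)\). By Lemma \ref{lem:cubes}, in all cases
\begin{equation}\label{eq:main}
    |g_Q-(y^m,0)|\leq C\sigma(x)\qquad\textrm{on }3Q.
\end{equation}
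Merge the \(g_Q\) along their first components, and extend the result \(g\) by zero to \(\{\Lambda=0\}\), where \(P\) vanishes. Then \(|g|^2=P\). Since \(m\geq2\), we have \(|\nabla^jg|\leq C\Lambda^{2-j}\) for \(j\leq2\), so \(\|g\|_{C^{1,1}}\leq C\). The estimate \eqref{eq:main} passes to \(g\), and \(\sigma\leq C\eta_*\).

It remains to show that \(g\) is regular. By \eqref{eq:main}, \(g\) is good at every thin point. At any other point outside \(Z\), the relevant functions \(\psi_Q\) and the outer maps \(g_Q\) are good by (G2). So \(g\) is good there unless some \(g_Q\) with \(Q\in\mathcal F\) is bad. Now (G4) and Lemma \ref{lem:count} give
\[
    \beta(g,t)\leq|Z|+Ct^{2-\e}\sum_{Q\in\mathcal F}\ell^{n-2+\e}\leq Ct^{2-3\e}.\qedhere
\]
\end{proof}

Now let \(f\) be general. Take an integer \(M\geq K/\e\) and use the cubes of Lemma \ref{lem:rho}. Apply (\(*_M\)) to each rescaling of \(\ell^{-2M}f\), undo the rescaling, and stack the results. We obtain \(g\) with \(|g|^2=f\) and \(|\nabla^jg|\leq C\rho^{M-j}\) for \(j\leq2\), so \(\|g\|_{C^{1,1}}\leq C\). If \(\rho(z)\leq t^\e\), then \(|g|\leq Ct^K\) on \(D(z,t)\), and \(g\) is good at \((z,t)\). Otherwise only cubes with \(\ell\geq ct^\e\) are relevant. By (G2) and (G4),
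\begin{equation}\label{eq:top}
    \beta(g,t)\leq Ct^{2-\e}\sum_{\ell(Q)\geq ct^\e}\ell^{n-2+\e}\leq Ct^{2-3\e},
\end{equation}
because the cubes have bounded total volume. This completes the induction on \(n\).

We have proved Theorem \ref{main 4} for \(r=1\) and smooth data. For \(C^N\) data, mollify and pass to a uniform limit; the bound on the measure of the bad set survives by Fatou's lemma. Finally, given a non-negative \(f\in C^N(\R^n)\), write \(f=\sum\psi_i^2f\) using a partition of unity at unit scale. Apply Theorem \ref{main 4} to a small multiple of each term, and add summands with disjoint supports. Theorem \ref{main 1} then follows from Lemma \ref{lem:sob}.\hfill\qedsymbol

\section{Removing Denominators}

Matrix decompositions cannot be multiplied as in case \textit{(b)} above. Instead we will find a decomposition with a denominator, and then cancel the denominator by a variable isometry. In this section all matrices are complex, and \(\iota\) denotes the inclusion \(v\mapsto(v,0)\).

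\begin{defn}
Let \(a\geq0\). A \emph{fraction over} \(a\) is a pair \((W,A)\) of matrix functions supported in a fixed ball, with \(W\) continuous and \(A\) controlled, such that \(W^*W=aA\) and \(|A|\leq Ca\). A \emph{gauge} is a \(C^1\) matrix function \(R\), defined where \(a>0\) in that ball, with \(R^*R=I\). It \emph{resolves} the fraction if \(B=RW/\sqrt a\), extended by zero, satisfies
\[
    \E(B)\leq C(1+\E'(W)).
\]
\end{defn}

Here \(\E'\) and \(\beta'\) are computed with other parameters \(K'\), \(\e'\leq\e\) and \(C'\). As with \(N\), each statement asserts that suitable \(K'\) and \(\e'\) exist, independently of all bounds. The constant \(C'\) is arbitrary, and the constants in the conclusion may depend on it. Note that \(B^*B=A\), \(|W|\leq Ca\) and \(|B|\leq C\sqrt a\).

To bound gradients of gauges we use
\[
    \gamma_d(a)=1+\sum_{i=1}^d|\nabla^i\log a|^{1/i}.
\]
This quantity is subadditive under products and quotients, and a controlled diffeomorphism changes it by a bounded factor. For a Weierstrass polynomial, \(\partial_y^{2m}P=(2m)!\) gives
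\begin{equation}\label{eq:gamma}
    \gamma_{2m}(P)\geq cP^{-1/2m}\geq\frac{c}{|y|+\eta}.
\end{equation}

\begin{thm}\label{thm:divide}
Let \(a\geq0\) be controlled and let \(M\geq K/\e\) be an integer. Every fraction over \(a\) is resolved by a gauge satisfying \(|\nabla R|\leq C(\gamma_{2M}(a)+a^{-1/2M})\).
\end{thm}

Fractions can be localized as follows. Suppose that \(a\leq C\ell^{2m}\) on \(5Q\), and let \(\zeta\) be a cutoff which equals \(1\) on \(3Q\) and is supported in \(4Q\). Rescaling \(\ell^{-2m}(\zeta W,\zeta^2A)\) gives a fraction \((W^Q,A^Q)\) over the rescaling of \(\ell^{-2m}a\), since \(A^Q\) is controlled by interpolation. If \(K'\geq2m\), then at small scales \(W^Q\) is good, with a larger constant \(C'\), wherever \(W\) is good at the corresponding point and scale. The cubes \(5Q\) have bounded overlap, so for any subfamily \(\mathcal F\),
\begin{equation}\label{eq:sum}
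    \sum_{Q\in\mathcal F}\ell^{n-2+\e}(1+\E'(W^Q))\leq C\sum_{Q\in\mathcal F}\ell^{n-2+\e}+C\E'(W).
\end{equation}

In the next three lemmas \((W,A)\) is a fraction over a Weierstrass polynomial \(P\) of degree \(2m\), and \(K_0=4m^2K\). The first says that nothing needs to be done where the slab is very thin.

\begin{lem}\label{lem:thin}
Let \(t\) be small and \(\delta=T^{K_0}\). Suppose that on \(D(z,4T)\) we have \(\eta\leq C\delta\) and \(|R-\sgn(y)^m\iota|\leq C\delta/|y|\), and that \(W\) is within \(C\delta\) of a polynomial \(V\) of degree at most \(C\) there. Then \(B=RW/\sqrt P\) is good at \((z,t)\).
\end{lem}

\begin{proof}
Put \(\delta_1=\delta^{1/2m^2}=T^{2K}\leq Ct^K\). For \(|y|\geq\delta_1\), the hypotheses give \(B=\iota W/y^m+O(\delta_1)\). If \(z\) is at distance at least \(T\) from \(\{y=0\}\), we finish by (G2).

Otherwise \(|V|\leq C\delta\) on the segments \(|y|\leq\delta^{1/m}\) over the projection of \(D(z,t)\). So the coefficients of \(1,y,\dots,y^{m-1}\) in \(V\) are \(O(\delta^{1/m})\), and \(W=y^mV_1+O(\delta^{1/m})\) for a polynomial \(V_1\). Hence \(B=\iota V_1+O(\delta_1)\) for \(|y|\geq\delta_1\). For \(|y|\leq2\delta_1\) we have \(|B|\leq C\sqrt P\leq C\delta_1\). Thus \(V_1=O(\delta_1)\) for \(\delta_1\leq|y|\leq2\delta_1\), and therefore also for \(|y|\leq\delta_1\). It follows that \(B=\iota V_1+O(\delta_1)\) on all of \(D(z,t)\).
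\end{proof}

The second lemma carries out the cancellation.

\begin{lem}\label{lem:complex}
Let \(P=\theta^{2m}p(x,y/\theta)\) be as in Lemma \ref{lem:cubes}(3a). The fraction is resolved by a gauge satisfying
\begin{equation}\label{eq:gauge}
    |\nabla R|\leq\frac{C}{|y|+\theta},\qquad|R-\sgn(y)^m\iota|\leq\frac{C\theta}{|y|}.
\end{equation}
\end{lem}

\begin{proof}
The scalar gauge \(R_0=(\overline{p_+}/\sqrt p)(x,y/\theta)\) satisfies \eqref{eq:gauge}, and \(|\nabla^j(R_0/\sqrt P)|\leq C(|y|+\theta)^{-m-j}\). If \(\theta\geq c\) it resolves the fraction, so we assume that \(\theta\) is small. We will replace \(R_0\) by better gauges on boxes \(\Omega(x,\tau)=D(x,\tau)\times[-\tau,\tau]\).

Put \(b=m+C'\), fix an integer \(j_0\geq(K+bK_0)/\e\), and let \(C_2\) be a large constant. For \(\theta\leq\tau\leq1\), call \((x,\tau)\) \emph{admissible} if on \(\Omega(x,\tau)\) there are a unitary matrix function \(R\) and a map \(u\) such that, for \(j\leq j_0\),
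\begin{gather*}
    |\nabla^jR|\leq C_2(|y|+\theta)^{-j},\qquad|R-\sgn(y)^mI|\leq C_2\theta/|y|,\\
    |RW/\sqrt P-u|\leq C_2\theta^{2K},\qquad|\nabla^ju|\leq C_2\theta^{-b}\tau^{-j}.
\end{gather*}
Let \(\chi(x)\) be the supremum of the admissible \(\tau\), or \(\theta\) if there are none. Admissibility passes to smaller boxes, so \(\chi\) is \(1\)-Lipschitz. With \(\e_1=\e/K_0\), we claim that in a fixed ball
\begin{equation}\label{eq:chi}
    |\{x:\chi(x)<\tau\}|\leq C\tau\theta^{-\e_1}+C\tau^{1-\e}\E'(W).
\end{equation}

We may assume \(\theta<\tau\leq1\). Put \(\delta=\theta^{2^m(2K+m)}\). Let \(\omega(x)\) be the supremum of those \(\lambda\leq\theta^{\e_1}\) for which \(W\) is within \(\delta\) of a polynomial of degree at most \(C'\) on \(\Omega(x,\lambda)\). This function is also \(1\)-Lipschitz. Suppose that \(\omega_1=\omega(x_1)/2\geq\tau\), and let \(V\) be such a polynomial on \(\Omega(x_1,\omega_1)\). If \(N\) is large, then on this box \(A\) and the coefficients of \(p\) are within \(C\delta\) of their Taylor polynomials. Write \(\tilde A\) and \(\tilde p\) for the resulting approximations. For \(x\in D(x_1,\omega_1)\), the polynomial \(V_x(Y)=V(x,\theta Y)\) has bounded coefficients, and
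\[
    V_x^*V_x=\theta^{2m}\tilde p(x,Y)\tilde A(x,\theta Y)+O(\delta)
\]
for \(|Y|\leq1\), hence coefficientwise. Lemma \ref{lem:descent} provides roots \(\zeta_i\) of \(\tilde p\) and projections \(\Pi_i\). The conditions on them are semialgebraic of bounded complexity, so they can be chosen as semialgebraic functions of \(x\) of bounded complexity.

By Lemma \ref{lem:semialg}, for \(x\) outside a fraction \(C\tau/\omega_1\) of \(D(x_1,\omega_1)\), their derivatives of order \(j\leq j_0\) are \(O(\tau^{-j})\) on \(D(x,\tau)\). For such \(x\), let \(R=E_m\cdots E_1/\sqrt{\tilde p}\), and let \(\theta^mu\) be the quotient of \(E_m\cdots E_1V_x\) by \(\tilde p\), both evaluated at \(Y=y/\theta\). Then
\[
    RW/\sqrt P=u+O(\theta^{-m}\delta^{2^{-m}})=u+O(\theta^{2K}).
\]
The other three estimates follow by differentiation, since \(\theta^mu\) has degree at most \(C'\) in \(Y\) and \(|Y|\leq1/\theta\). So \((x,\tau)\) is admissible. Covering by such balls with bounded overlap, we obtain
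\[
    |\{\chi<\tau\}|\leq C\int\min\{1,\tau/\omega(x)\}\,dx.
\]

Now suppose that \(\omega(x)<\lambda\leq\theta^{\e_1}\), with \(\lambda\) dyadic. If \(K'\) is large and \(\theta\) is small, then \(C'(4\lambda)^{K'}\leq\delta\), so \(W\) is bad at \(((x,y),4\lambda)\) whenever \(|y|\leq\lambda\). Therefore \(|\{\omega<\lambda\}|\leq C\lambda^{1-\e}\E'(W)\). Summing over dyadic \(\lambda\geq\tau\) proves \eqref{eq:chi}.

Take the cubes of \(\Lambda=|y|+\theta+\chi(x)\). If \(\chi(x_Q)\geq4(|y_Q|+\theta)\), then \(3Q\) lies in the admissible box \(\Omega(x_Q,\chi(x_Q)/2)\), and we let \(R_Q\) be the gauge of that box. Otherwise let \(R_Q=R_0I\). Merging the \(R_Q\) gives a gauge \(R\) which satisfies \eqref{eq:gauge}.

Suppose that \(W\) is good at \((z,4T)\). If \(\theta\leq t^{K_0}\), then \(B\) is good at \((z,t)\) by Lemma \ref{lem:thin}. So let \(\theta>t^{K_0}\), and suppose that \(\Lambda(z)\geq C_1T\) for a large \(C_1\). Each relevant map \(R_QW/\sqrt P\) is then good by (G2). When \(R_Q=R_0I\), this is because \(|y|+\theta\geq cT\). On an admissible box we use the approximation \(u\) if \(t\geq\theta^2\). If \(t<\theta^2\), we use instead that \(|\nabla^j(R_Q/\sqrt P)|\leq C\theta^{-m-j}\) and \(\theta\geq cT\). Finally, \eqref{eq:chi} gives
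\[
    |\{\Lambda<C_1T\}|\leq CT\big(Tt^{-\e}+T^{1-\e}\E'(W)\big).
\]
Adding \(\beta'(W,4T)\leq CT^{2-\e}\E'(W)\), we get \(\beta(B,t)\leq Ct^{2-3\e}(1+\E'(W))\).
\end{proof}

The third lemma is the counterpart of Lemma \ref{lem:scalar}.

\begin{lem}\label{lem:matrix}
Every fraction over a Weierstrass polynomial \(P\) of degree \(2m\) is resolved by a gauge satisfying \(|\nabla R|\leq C\gamma_{2m}(P)\) and \(|R-\sgn(y)^m\iota|\leq C\eta_*/|y|\).
\end{lem}

\begin{proof}
For \(m=0\) take \(R=I\). Let \(m\geq1\), and assume the lemma in lower degrees. If \(a=uP_0\) locally, then after a cutoff a fraction \((W,A)\) over \(a\) gives the fraction \((W,uA)\) over \(P_0\). So Lemma \ref{lem:prep} and a finite stacking yield the following.
\begin{itemize}
    \item[(\(**_m\))] Let \(a\geq0\) be controlled and of type less than \(2m\) on \(5Q_0\). Every fraction over \(a\) supported in \(4Q_0\) is resolved by a gauge on \(4Q_0\) with \(|\nabla R|\leq C\gamma_{2m}(a)\).
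\end{itemize}
As before we may assume \(a_1=0\), and we use the cubes of Section 4. On an outer cube let \(R_Q=\sgn(y)^m\iota\). On a thick cube apply (\(**_m\)) to \((W^Q,A^Q)\). On a frozen cube in case \textit{(a)}, apply Lemma \ref{lem:complex}.

In case \textit{(b)} we have \(P^Q=P_1P_2\). First resolve the fraction \((W^Q,P_2A^Q)\) over \(P_1\) by a gauge \(R_1\). Then resolve the fraction \((R_1W^Q/\sqrt{P_1},A^Q)\) over \(P_2\) by a gauge \(R_2\). The first step is carried out with the parameters \(K'\) and \(\e'\) which the second requires. The product \(R_2R_1\) resolves \((W^Q,A^Q)\), and it is within \(C\theta/|y|\) of \(\sgn(y)^m\iota\). At each point one of the two factors, say \(P_2\), has no root within \(c(|y|+\theta)\) of \(y\). Then \(\gamma_{2m}(P_2)\leq C/(|y|+\theta)\leq C\gamma_{2m}(P^Q)\) by \eqref{eq:gamma}, and so also \(\gamma_{2m}(P_1)\leq C\gamma_{2m}(P^Q)\). Hence \(|\nabla(R_2R_1)|\leq C\gamma_{2m}(P^Q)\).

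Undo the rescalings. By \eqref{eq:gamma} we have \(1/\ell\leq C\gamma_{2m}(P)\), so in all cases
\[
    |\nabla R_Q|\leq C\gamma_{2m}(P),\qquad|R_Q-\sgn(y)^m\iota|\leq C\sigma(x)/|y|\qquad\textrm{on }3Q.
\]
Merge the \(R_Q\) along their top square blocks. The resulting gauge \(R\) satisfies the same two estimates.

Suppose that \(W\) is good at \((z,4T)\). If \(z\) is thin, then \(B\) is good at \((z,t)\) by Lemma \ref{lem:thin}. At any other point outside \(Z\), the outer cubes contribute good terms by (G2). So \(B\) is good there unless \(R_QW/\sqrt P\) is bad for some \(Q\in\mathcal F\). By (G4), \eqref{eq:sum} and Lemma \ref{lem:count},
\[
    \beta(B,t)\leq\beta'(W,4T)+|Z|+Ct^{2-\e}\sum_{Q\in\mathcal F}\ell^{n-2+\e}(1+\E'(W^Q))\leq Ct^{2-3\e}(1+\E'(W)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divide}]
Take the cubes of Lemma \ref{lem:rho} for \(f=a\), apply (\(**_M\)) to each localized fraction, and stack the gauges. The gradient estimate holds because \(1/\ell\leq Ca^{-1/2M}\) on \(3Q\). If \(\rho(z)\leq t^\e\), then \(|B|\leq C\sqrt a\leq Ct^K\) on \(D(z,t)\). The remaining cubes are summed as in \eqref{eq:top}, with the help of \eqref{eq:sum}.
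\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{main 2}}{2}}

Let \(A\geq0\) be a controlled Hermitian \(r\times r\) matrix function supported in a fixed ball, and let \(a=\tr A\). Write \(\lip B(z)=\limsup_{z'\to z}|B(z')-B(z)|/|z'-z|\). We prove by induction on \(r\) that, for any given \(q\geq1\), there is a regular \(B\) with \(B^*B=A\) and the following property.
\begin{itemize}
    \item[(L\(_q\))] If \(0<\tau\leq1\), \(\tau^q\leq\mu\), and \(a\leq\mu^2\) on \(D(z,\tau)\), then \(\lip B(z)\leq C\mu/\tau\).
\end{itemize}
The case \(r=0\) is vacuous. For \(r\geq1\), put \(A_i=A_{ii}A-(Ae_i)(Ae_i)^*\). This matrix is positive semidefinite by the Cauchy--Schwarz inequality, and its \(i^{\mathrm{th}}\) row and column vanish. By induction \(A_i=W_i^*W_i\), where \(W_i\) satisfies (L\(_{2q}\)) and is regular with any parameters we choose. Summing over \(i\) gives
\[
    aA=A^2+\sum_{i=1}^rA_i=W^*W,
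\]
where \(W\) is the block column \((A,W_1,\dots,W_r)\). Thus \((W,A)\) is a fraction over \(a\). Apply Theorem \ref{thm:divide} with \(M\geq q\), choosing the \(W_i\) so that \(\E'(W)\leq C\). Then \(B=RW/\sqrt a\) is regular and \(B^*B=A\).

To verify (L\(_q\)), note that \(\tilde a=\mu^{-2}a(z+\tau\,\cdot\,)\) is controlled on the unit ball, by interpolation. Since it is non-negative, \(|\nabla\tilde a|\leq C\sqrt{\tilde a}\) on the ball of radius \(\frac12\). If \(a(z)=0\), the claim follows from \(|B|\leq\sqrt a\). Otherwise put \(\tau_1=\tau\sqrt{a(z)}/2\mu\). At the origin \(|\nabla^j\tilde a|\leq C\tilde a^{1-j/2}\) for \(1\leq j\leq2M\), and \(\tau a(z)^{-1/2M}\leq\tilde a^{-1/2}\). Therefore
\[
    |\nabla R(z)|+|\nabla\log a(z)|\leq C/\tau_1.
\]
On \(D(z,\tau_1)\) we have \(a\leq Ca(z)\), so \(|A|\leq Ca(z)\) and \(\tr A_i\leq Ca(z)^2\). Moreover \(\tau_1^{2q}\leq a(z)\). Interpolation for \(A\), and (L\(_{2q}\)) for the \(W_i\), now give \(\lip W(z)\leq Ca(z)/\tau_1\). Since \(|W|\leq Ca\), we conclude that
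\[
    \lip B(z)\leq C\sqrt{a(z)}/\tau_1\leq C\mu/\tau.
\]
This completes the induction.

Taking \(\tau=1\) in (L\(_1\)) shows that \(B\) is Lipschitz. If \(A\) is real, then the real and imaginary parts of \(B\), placed one above the other, form a real factor of \(A\). Mollifying as in Section 5 completes the proof of Theorem \ref{main 4}. Theorem \ref{main 2} follows by a partition of unity and Lemma \ref{lem:sob}.\hfill\qedsymbol

\section{Proof of Theorem \texorpdfstring{\ref{main 3}}{3}}

The form \(|w|^4\) on \(\mathbb C\) can be written both as \((|w|^2)^2\) and as \(|w^2|^2\). Arbitrarily small perturbations can force either choice, and we make them alternate along a subspace of codimension two.

Write \(z=(x,w)\in\R^{n-2}\times\mathbb C\). Let \(\chi\) be a smooth \(1\)-periodic function which equals \(1\) on \([\frac18,\frac38]\) and vanishes near \([\frac12,1]\). For large \(j\) choose disjoint intervals \(I_j\subset[0,1]\) of length comparable to \(j^{-2}\), with endpoints in \(2^{-j}\mathbb Z\), and put \(\delta_j=2^{-j^2}\). Define
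\[
    a(x)=\delta_j\chi(2^jx_1),\qquad b(x)=\delta_j\chi(2^jx_1-\tfrac12)\qquad\textrm{for }x_1\in I_j,
\]
and \(a=b=0\) elsewhere. These functions are smooth and \(ab=0\). Identifying \(\xi\in\R^2\) with a complex number, set
\begin{align*}
    f&=|w^2-a\bar w|^2-2b^2|w|^2+b^4,\\
    \langle A\xi,\xi\rangle&=(|w|^2+a^2+b^2)|\xi|^2+2\re\big((aw+b\bar w)\xi^2\big).
\end{align*}
Where \(b=0\), these expressions equal \(|w^2-a\bar w|^2\) and \(|w\xi+a\bar\xi|^2\). Where \(a=0\), they equal \((|w|^2-b^2)^2\) and \(|\bar w\xi+b\bar\xi|^2\). So \(f\geq0\) and \(A\geq0\). For \(r>2\) we enlarge \(A\) by zeros, and it suffices to treat \(r=2\). We refer to the cases \((a,b)=(1,0)\) and \((a,b)=(0,1)\) as the first and second models.

Polynomial decompositions of the two models are distinguished by a seminorm \(J\) of their top-order derivatives at \(w=0\). In the scalar case let \(J=|\Delta g(0)|\), and let \(g\) be quadratic. For the first model, \(g\) vanishes at \(0\) and at the cube roots of unity, and averaging over these roots gives \(J=0\). For the second, \(g\) vanishes on the unit circle. So it is \(|w|^2-1\) times a unit vector, and \(J=4\).

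In the matrix case, write the affine part of \(B(w)\xi\) at \(w=0\) as \(\re(v_0\xi+v_1w\xi+v_2\bar w\xi)\) with \(v_i\in\mathbb C^\nu\), and let \(J=|v_2|\). Let \(B\) be affine. For the first model, \(B(w)\xi\) vanishes when \(\xi=e^{i\vartheta}\) and \(w=-e^{-2i\vartheta}\). The coefficient of \(e^{3i\vartheta}\) then gives \(J=0\). For the second, the same argument gives \(v_1=0\). Comparing leading terms, we get \(|\re(v_2\bar w\xi)|=|w||\xi|\), so \(J=\sqrt2\).

Now suppose that \(f\) or \(A\) has a decomposition \(u\in W^{s,p}_{\loc}\) with \(s>k+2/p\), where \(k=2\) for \(f\) and \(k=1\) for \(A\). Choose \(0<\kappa<1\) and a non-integer \(s'\) with \(k+2/p+\kappa<s'<s-\kappa\). After a cutoff outside a large ball, \(\|u(\cdot+h)-u\|_{W^{s',p}}\leq C|h|^\kappa\). We restrict to the planes on which \(x\) is constant, using the Fubini property of \(W^{s',p}\) and the embedding \(W^{s',p}(\R^2)\subset C^{k,\kappa}(\R^2)\) \cite{Triebel}. This shows that \(H(x)=\|u(x,\cdot)\|_{C^{k,\kappa}}\) belongs to \(L^p\), and that \(J(x)=J(u(x,\cdot))\) satisfies
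\begin{equation}\label{eq:J}
    \|J(\cdot+h)-J\|_{L^p(\R^{n-2})}\leq C|h|^\kappa.
\end{equation}

Consider points \(x\in[0,1]^{n-2}\) with \(H(x)\leq j^3\), at which \(a\) or \(b\) equals \(\delta_j\). The map \(w\mapsto\delta_j^{-k}u(x,\delta_jw)\) decomposes the corresponding model on \(\{|w|\leq2\}\). Its derivatives of order \(k\) have H\"older seminorm at most \(j^3\delta_j^\kappa\), which tends to zero. By the Arzel\`a--Ascoli theorem, any sequence of such maps with \(j\to\infty\) has a subsequence converging in \(C^k\) to a polynomial decomposition of degree at most \(k\). So for large \(j\) we have \(J(x)\leq\frac14\) if \(a(x)=\delta_j\), and \(J(x)\geq\frac54\) if \(b(x)=\delta_j\).

Translation by \(h=2^{-j-1}e_1\) carries \(\{a=\delta_j\}\) to \(\{b=\delta_j\}\) within \(I_j\times[0,1]^{n-3}\). These sets have measure at least \(cj^{-2}\), while \(|\{H>j^3\}|\leq Cj^{-3}\). Hence \(\|J(\cdot+h)-J\|_p^p\geq cj^{-2}\) for large \(j\), which contradicts \eqref{eq:J}.\hfill\qedsymbol

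\end{document}
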